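\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hR}{\widehat R}

\begin{document}
\title[Absolutely continuous spectrum on planar graphs]{Absolutely continuous spectrum on stationary planar graphs of large negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider stationary nearest neighbor operators on unimodular random planar graphs of large mean degree $d$. We prove that, at distance more than $\eps\sqrt d$ from the value of the potential at the root, the singular part of the spectral measure of the root has expected mass at most $\eps$. The potential is arbitrary, and neither independence nor periodicity is assumed. In particular, pinched and sufficiently negative curvature forces absolutely continuous spectrum for the adjacency operator and the normalized Laplacian. The proof rests on a quantitative unique continuation estimate, obtained by cutting the plane along random paths.
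\end{abstract}
\maketitle

\section{Introduction}

Negative curvature of a planar graph is known to control the location of the spectrum and the supports of eigenfunctions, see the survey \cite{K}. Bonnefont, Gol\'enia and Keller \cite{BGK} showed that the Laplacian of a planar graph of large degree is a bounded perturbation of the Laplacian of a spanning tree, and they derived eigenvalue asymptotics and a unique continuation theorem. If all degrees equal $d$, their estimates confine the spectrum to $[d-2\sqrt d,d+2\sqrt d]$, up to a bounded error. They leave open the type of this spectrum, which is not stable under bounded perturbations. This paper is about the spectral type.

We first recall what is known. On trees, absolutely continuous spectrum has been established for the Anderson model \cite{Kl,ASW,FHS,KLW,AW} and for Galton--Watson trees of large mean degree \cite{AB}. These proofs use the exact recursion for the Green function of a tree, together with independence or weak correlations.

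For planar graphs with cycles there is no such recursion. Non-positive corner curvature excludes finitely supported eigenfunctions \cite{KLPS}. Using the method of \cite{BSV}, Nachmias \cite{N} excluded all eigenvalues for regular hyperbolic tessellations, and Bordenave \cite{B2} proved logarithmic regularity of spectral measures, for example on surface groups. The lack of methods for absolute continuity is pointed out in \cite{B2}. The closest result to ours is due to Becker and Oltman \cite{BO}. They obtain absolutely continuous spectrum on the tessellation with five squares at each vertex, for weak independent potentials with a bounded density. Their proof resamples the potential at single sites, so it requires the disorder.

We show that for large degree the geometry alone produces absolutely continuous spectrum, provided that the graph and the operator are stationary. The faces are arbitrary, the degrees and the potential may be unbounded, and all correlations are allowed. Thus periodic, quasi-periodic and random models are covered by one statement, Theorem~\ref{t:main}.

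The idea is as follows. Let $g_x$ be the diagonal Green function and $a(x,y)$ the edge weights. The kernel $|a(x,y)|^2|g_xg_y|$ describes how the $\ell^2$ mass of a solution passes from one generation of a subtree to the next. By planarity this remains true, outside of a small set, arbitrarily close to the real axis. As the Green function is square summable, the kernel is at most critical. At a small fixed distance from the axis it is almost critical. Since $\log|g_xg_y|$ is harmonic in the energy, $g_xg_y$ can hardly change on the way to the axis, and this leaves little room for singular spectrum. The use of harmonicity follows \cite{ASW}. The kernel is the analogue of the saturated self-energy operator of \cite{AEK}.

After fixing notation we state the results. Section~\ref{s:geo} contains the geometry and Section~\ref{s:decay} a decay estimate for the Green function. The unique continuation argument is in Section~\ref{s:uc}. Section~\ref{s:dyson} treats energies away from the real axis, and Section~\ref{s:ac} completes the proofs.

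\subsection{Set up and definitions}
A \emph{planar graph} $G=(V,E)$ is a connected simple graph embedded in $\R^2$ so that each compact set meets finitely many edges. The embedding orders the neighbors of each vertex cyclically. An \emph{arc at $x$} is an interval in this order. The curvature is
\[
\kappa(x)=1-\frac{\deg(x)}2+\sum_f\frac1{\deg(f)},
\]
where $f$ runs through the faces at $x$, with multiplicity. If $G$ has at least three vertices, then
\begin{equation}\label{e:curv}
2(1-\kappa)\le\deg\le6(1-\kappa).
\end{equation}
So large mean degree is the same as very negative mean curvature.

We consider operators on $\ell^2(V)$ of the form
\[
H\ph(x)=q(x)\ph(x)+\sum_{y\sim x}a(x,y)\ph(y),\qquad q(x)\in\R,\quad a(y,x)=\overline{a(x,y)},\quad|a|\le1.
\]
An object built measurably from $(G,H)$ is \emph{invariant} if it is respected by all isomorphisms that preserve the cyclic orders, $a$ and $q$. A random triple $(G,H,o)$ with $o\in V$ is \emph{stationary}, or \emph{unimodular}, if the mass transport principle
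\[
\E\sum_xk(o,x)=\E\sum_xk(x,o)
\]
holds for all invariant $k\ge0$, see \cite{AL,AHNR}. Examples are regular tessellations with coefficients whose law is invariant under the orientation preserving symmetries, invariant percolation clusters in them, and unimodular random maps embedded as above. Periodic operators are included by taking $o$ at random in a fundamental domain.

In this setting $H$ is almost surely essentially self-adjoint on the finitely supported functions, see \cite{B1}. We write the spectral measure of $\delta_o$ as
\[
\mu_o=\mu_o^{\rm ac}+\mu_o^{\rm sing},\qquad\mu_o^{\rm ac}(dt)=\rho_o(t)\,dt.
\]

\subsection{Main results}

\begin{thm}\label{t:main}
For every $\eps>0$ there are $d_0$ and $M$ with the following property. Let $(G,H,o)$ be stationary, $G$ planar, $d\ge d_0$ and $\E\deg(o)\le d$. Then, with $\Omega=\{t:|t-q(o)|>\eps\sqrt d\}$,
\[
\E\Big[\mu_o^{\rm sing}(\Omega)+\int_\Omega\Big(\rho_o(t)-\frac M{\sqrt d}\Big)_+dt\Big]\le\eps.
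\]
\end{thm}

To get absolutely continuous spectrum we only need $\Omega$ to carry spectral mass. This holds once a fixed proportion of the edges is non-degenerate.

\begin{thm}\label{t:exist}
For every $L\ge1$ there are $c>0$ and $d_0$ with the following property. Let $(G,H,o)$ be stationary, $G$ planar, $d\ge d_0$, $\E\deg(o)\le d$ and
\begin{equation}\label{e:nondeg}
\E\sum_{y\sim o}|a(o,y)|^2\,1\big\{\deg(o),\deg(y)\le Ld,\ |q(o)-q(y)|\le L\sqrt d\big\}\ge\frac dL.
\end{equation}
Then $\E\mu_o^{\rm ac}(\R)\ge c$ and $\E\Leb\{\rho_o>0\}\ge c\sqrt d$.
\end{thm}

\begin{rem}
(a) Stationarity is needed. A radial tree with degrees in $\{d,d+1\}$ has no absolutely continuous spectrum unless its branching is eventually periodic \cite{BF}. Planarity is needed as well, as finite $d$-regular graphs show.

(b) The energies near $q(o)$ have to be excluded. For the adjacency operator of the $(d,2d)$-biregular tree, $\E\mu_o(\{0\})=1/3$.

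(c) The right-hand side in Theorem~\ref{t:main} cannot be zero, since percolation has finite clusters. We do not prove pure absolute continuity for any model, and our proof gives no value for $d_0$.
\end{rem}

\subsection{Consequences for Laplacians}
The first consequence assumes only stationarity and a curvature bound.

\begin{cor}\label{c:curv}
For every $L\ge1$ there is $k_0$ such that the following holds. If $(G,o)$ is a stationary planar graph with $-Lk\le\kappa\le-k$ for some $k\ge k_0$, then the adjacency operator and the normalized Laplacian almost surely have non-empty absolutely continuous spectrum.
\end{cor}

The second concerns the operators $\Delta+q$ of \cite{BGK}, where $\Delta\ph(x)=\sum_{y\sim x}(\ph(x)-\ph(y))$.

\begin{cor}\label{c:lap}
Let $(G,\Delta+q,o)$ be stationary, $G$ planar, $d=\E\deg(o)<\infty$ and
\[
\E|\deg(o)-d|+\E|q(o)|\le L\sqrt d.
\]
\begin{itemize}
\item[(a)] If $d\ge d_0(L)$, then $\E\mu_o^{\rm ac}(\R)\ge c(L)>0$.
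\item[(b)] Let $\eps>0$. If $L$ is small enough and $d$ is large enough, both depending only on $\eps$, then $\E\mu_o^{\rm ac}([d-2\sqrt d,d+2\sqrt d])\ge1-\eps$.
\end{itemize}
\end{cor}

\section{The geometry of the core}\label{s:geo}

From now on we divide $H$ by $\sqrt d$ and keep the letters $H$ and $q$. Thus $|H(x,y)|\le d^{-1/2}$ for $x\ne y$. Until Section~\ref{s:proofs} we assume that $H$ is \emph{bounded}, meaning that $\sum_y|H(x,y)|$ has a deterministic bound. No estimate will depend on this bound. Throughout, $d$ is large, $C$ denotes absolute constants, and
\[
B=\lceil\log d\rceil,\qquad D=Bd,\qquad\theta=d^{-1/4},\qquad\nu=\max\{1,\deg/D\}.
\]
Note that $\E\nu(o)\le2$. We write $\|\ph\|_\nu^2=\sum\nu|\ph|^2$. We use the following case of \cite[Theorem~1.2(a)]{BGK}.

\begin{thm}\label{t:tree}
A planar graph with $\deg\ge7$ has a spanning tree which contains all but at most four of the edges at each vertex.
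\end{thm}

Delete all vertices of degree at most six, and repeat this indefinitely. The set $K$ of surviving vertices is the \emph{core}. Each of its vertices has at least seven neighbors in $K$, so Theorem~\ref{t:tree} applies to its components. At most six edges disappear with each deleted vertex. By mass transport,
\begin{equation}\label{e:core}
\E\#\{y\sim o:\{o,y\}\not\subseteq K\}\le12.
\end{equation}

For distinct $x,x'\in K$ write $x\approx x'$ if $x\sim x'$, or if $x$ and $x'$ are neighbors of some $y\in K$ at distance at most $2B$ in the cyclic order at $y$. Cyclic distances always refer to $G$.

\begin{lemma}\label{l:sparse}
Two distinct vertices of $K$ have at most ten common neighbors in $K$. Moreover, for $\ph\ge0$,
\[
\sum_{x\approx x'}\ph(x)\ph(x')\le CB\sqrt D\,\|\ph\|_\nu^2.
\]
\end{lemma}
\begin{proof}
Root a tree from Theorem~\ref{t:tree} in each component of $K$. Let $\Pi(x)$ be the set of neighbors of $x$ in $K$ which are not children of $x$, so $|\Pi(x)|\le5$. A common neighbor of $x$ and $x'$ is not a child of both. Hence it lies in $\Pi(x)\cup\Pi(x')$, which proves the first claim.

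Let $O(x)$ consist of $\Pi(x)$ and of those $x'\in K\setminus\{x\}$ within cyclic distance $2B$ of $x$ at some $y\in\Pi(x)$. Then $|O(x)|\le5(4B+1)$, and $x\approx x'$ implies $x'\in O(x)$ or $x\in O(x')$. Each $x'$ lies in at most $(4B+1)\deg(x')$ sets $O(x)$. Now sum $2\ph(x)\ph(x')\le\sqrt D\ph(x)^2+\ph(x')^2/\sqrt D$ over $x\in K$ and $x'\in O(x)$.
\end{proof}

\section{Decay of the Green function}\label{s:decay}

Let $R_z=(H-z)^{-1}$. In this section and the next, $\eta>0$ is arbitrary and $R=R_{t+i\eta}$ with $t\in\R$. All estimates are uniform in $\eta$. We use the weak type inequality for finite complex measures \cite[Chapter~III]{Ga},
\begin{equation}\label{e:weak}
\Leb\Big\{t:\Big|\int\frac{\mu(dt')}{t'-t-i\eta}\Big|>\lambda\Big\}\le\frac{C\|\mu\|}\lambda,
\end{equation}
where $\|\mu\|$ is the total variation. The next lemma is a form of the majorization principle of Herz \cite{He}.

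\begin{lemma}\label{l:herz}
Let $k\ge0$ be an invariant kernel with $\sum k(x,y)\ph(x)\psi(y)\le N\|\ph\|_\nu\|\psi\|_\nu$ for all $\ph,\psi\ge0$. Let $(\xi_y)_{y\in V}$ be an invariant family in the unit ball of $\ell^2(V)$, and let $\mu_{xy}(I)=\langle\delta_x,1_I(H)\xi_y\rangle$. Then $\E\sum_yk(o,y)\|\mu_{oy}\|\le2N$.
\end{lemma}
\begin{proof}
For an interval $I$ let $\ph_x=|1_I(H)\delta_x|$ and $\psi_y=|1_I(H)\xi_y|$, with pointwise absolute values. Mass transport gives
\[
\E\sum_yk(o,y)|\mu_{oy}(I)|\le\E\sum_{y,w}k(o,y)\ph_o(w)\psi_y(w)=\E\sum_{x,y}k(x,y)\ph_x(o)\psi_y(o).
\]
By the hypothesis, Cauchy--Schwarz and mass transport again, this is at most
\[
N\big(\E\,\nu(o)\|1_I(H)\delta_o\|^2\big)^{1/2}\big(\E\,\nu(o)\|1_I(H)\xi_o\|^2\big)^{1/2}.
\]
The sum over a dyadic partition of $\R$ is therefore at most $N\E\nu(o)$. Refine the partition and use monotone convergence.
\end{proof}

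Let $\hR(x,y)=|R(x,y)|$ if $\deg(y)>D$. Otherwise let
\[
\hR(x,y)=|R(x,y)|+\max_{J\text{ arc at }y}\Big|\sum_{w\in J}R(x,w)H(w,y)\Big|.
\]
A \emph{chain} of length $n\ge1$ is a sequence $x_0\approx\dots\approx x_n$ whose inner vertices have degree at most $D$. It is \emph{bad} if $\hR(x_0,x_n)$ or $\hR(x_n,x_0)$ exceeds $\theta^n$.

\begin{lemma}\label{l:bad}
We have $\int\PP(\hR(o,o)>d^{1/8})\,dt\le CB^3d^{-1/8}$ and, for all $n\ge1$,
\[
\int\E\#\{\text{bad chains of length $n$ starting at $o$}\}\,dt\le d^{0.8n}.
\]
\end{lemma}
\begin{proof}
If $\deg(y)\le D$, number the neighbors of $y$ in cyclic order from a uniformly random start. Put
\[
\xi_y=\pm\delta_y+\sum_{J\text{ dyadic}}\pm\sum_{w\in J}H(w,y)\delta_w
\]
with independent uniform signs. Otherwise put $\xi_y=\delta_y$. Adding such independent marks preserves stationarity. There are at most $CB$ dyadic scales, so $\|\xi_y\|\le CB^2$, and each arc is a disjoint union of at most $CB$ dyadic intervals. If $\hR(x,y)>\lambda$, the Paley--Zygmund inequality therefore gives $|\langle\delta_x,R\xi_y\rangle|>\lambda/(CB)$ with probability at least $1/C$ over the signs. For $k$ as in Lemma~\ref{l:herz}, we obtain from \eqref{e:weak}
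\[
\int\E\sum_yk(o,y)1\{\hR(o,y)>\lambda\}\,dt\le CB^3N/\lambda.
\]
The identity kernel gives the first claim. For the second, let $k(x,y)$ count the chains of length $n$ from $x$ to $y$. Since $\nu=1$ at inner vertices, Lemma~\ref{l:sparse} allows $N=(CB\sqrt D)^n$. As $k$ is symmetric, mass transport gives the same bound with $\hR(y,o)$. Finally, $CB^3(CB\sqrt D/\theta)^n\le d^{0.8n}$.
\end{proof}

For $x\approx x'$ let $\beta(x,x')=\sum d^{-0.9(n-1)}$, summed over all bad chains in which $x$ is directly followed by $x'$, where $n$ is the length of the chain. This function is symmetric. The pair is \emph{light} if $\beta(x,x')\le d^{-0.01}$ and \emph{heavy} otherwise. A light pair is not a bad chain.

A neighbor $v$ of $y\in K$ is \emph{clean} if the neighbors of $y$ within cyclic distance $B$ of $v$ lie in $K$, and any two distinct vertices among these and $y$ form a light pair. We call $y\in K$ \emph{regular} if
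\begin{itemize}
\item[(R1)] $\hR(y,y)\le d^{1/8}$,
\item[(R2)] the sum of $d^{-0.9n}$ over the bad chains starting at $y$ is at most $1/8$,
\item[(R3)] all but at most $d^{0.9}$ neighbors of $y$ are clean.
\end{itemize}
For $1\le T\le B$ let
\[
U=\{x:\deg(x)\le Td,\ 1/T\le|R(x,x)|\le T\},
\]
and let $U'$ be the set of regular vertices in $U\cap K$. These sets depend on $t$. By \eqref{e:weak}, every realization satisfies
\begin{equation}\label{e:U}
\Leb\{t:o\in U\}\le CT.
\end{equation}

\begin{lemma}\label{l:regular}
$\int\PP(o\in(U\cap K)\setminus U')\,dt\le CTd^{-0.04}$.
\end{lemma}
\begin{proof}
For (R1) and (R2) use Lemma~\ref{l:bad} and Markov's inequality. If $o\in K$ violates (R3), then $o$ has more than $d^{0.85}$ neighbors outside of $K$, or there are more than $d^{0.85}$ heavy pairs among $o$ and its neighbors. The first event does not depend on $t$ and is controlled by \eqref{e:core} and \eqref{e:U}. For the second, Lemma~\ref{l:bad} and mass transport give
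\[
\int\E\sum_{x'}\beta(o,x')\,dt\le\sum_{n\ge1}n\,d^{-0.9(n-1)}d^{0.8n}\le2d^{0.8}.
\]
So the number of heavy pairs containing $o$ has integral at most $2d^{0.81}$. A pair has at most ten common neighbors in $K$. By mass transport, the number of heavy pairs among the neighbors of $o\in K$ has integral at most $Cd^{0.81}$. Markov's inequality finishes the proof.
\end{proof}

\section{Unique continuation along trees}\label{s:uc}

For $x\sim y$ define
\[
W(x,y)=|H(x,y)|^2\,|R(x,x)R(y,y)|\,1_U(x)1_U(y),
\]
and let $W(x,y)=0$ otherwise. The aim of this section is the following bound.

\begin{prop}\label{p:critical}
Let $T\ge1$, $\delta>0$ and $d\ge d_0(T,\delta)$. For each $\eta>0$ there is $\mathcal E\ge0$ with $\int\mathcal E(t)\,dt\le\delta$ such that, for all $t$ and all invariant $f:V\to[0,1]$,
\[
\E\sum_yf(o)W(o,y)f(y)\le\E f(o)^2+\mathcal E(t).
\]
\end{prop}

\subsection{Cutting the plane}
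Fix $t$, a realization and $c>0$, and let $d\ge d_0(T,c)$. Let $\mathcal C\subseteq U'$ be non-empty and connected, and suppose each of its vertices has at least $cd$ neighbors in $\mathcal C$. Take a spanning tree of $\mathcal C$ from Theorem~\ref{t:tree}, root it at $x_0$, and let $u=R\delta_{x_0}$. Let $V_j(x)$ be the set of descendants $j$ generations below $x$.

For a child $v$ of $y$, let $l$ and $r$ be the tree neighbors of $y$ that precede and follow $v$ in the cyclic order. We call $v$ \emph{admissible} if it is clean and $l,r$ are children of $y$, reached from $v$ within $B$ steps in the respective directions. At such vertices $u$ behaves almost as it would on a tree.

\begin{lemma}[Propagation Lemma]\label{l:prop}
If $v$ is an admissible child of $y$, then
\[
|u(v)+R(v,v)H(v,y)u(y)|^2\le\frac{CT^2}{d^{1/4}}\Big(\frac{|u(y)|^2}d+\sum_{j\ge0}2^{-j}\sum_{x\in V_j(l)\cup V_j(r)}|u(x)|^2\Big).
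\]
\end{lemma}
\begin{proof}
\emph{Rays without bad segments.} Each vertex has at least $8d^{0.9}$ children, and descending paths are chains. Given a descending path $p=(x_1,\dots,x_n)$, continue it by choosing children uniformly at random, and put
\[
\Phi(p)=\sum_{i\le n\le j,\ i<j}8^{j-n}\operatorname{Prob}\big((x_i,\dots,x_j)\text{ is bad}\big).
\]
By (R2), $\Phi\le1/8$ on one-vertex paths, and the mean of $\Phi$ over the one-step extensions of $p$ is at most $\Phi(p)/8+1/8$. So if $\Phi(p)<1$, at least half of these extensions satisfy $\Phi<1$. Always choosing uniformly among them, we obtain a random ray in which each step has conditional probability at most $d^{-0.9}$. The terms with $j=n$ show that no segment of the ray is bad. (A similar weight function is used in \cite{Mi} to avoid forbidden words.)

\emph{The cut.} Take independent rays $(l_1,l_2,\dots)$ and $(r_1,r_2,\dots)$ of this kind with $l_1=l$ and $r_1=r$. Let
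\[
\gamma=(\dots,l_2,l_1,y,r_1,r_2,\dots).
\]
Let $I\ni v$ be the arc at $y$ strictly between $l$ and $r$, so $|I|<2B$. Consider the chains
\[
(l_i,\dots,l_1,r_1,\dots,r_j),\qquad(w,l_1,\dots,l_j),\qquad(w,r_1,\dots,r_j),\qquad w\in I\cup\{y\}.
\]
A given chain of length $n$ occurs in one of these three forms with probability at most $d^{-0.9(n-1)}$. Since $v$ is clean, the probability that one of them is bad is at most
\[
\beta(l,r)+\sum_{w\in I\cup\{y\}}\big(\beta(w,l)+\beta(w,r)\big)\le(4B+1)d^{-0.01}\le\tfrac12.
\]
A vertex of $V_j(l)\cup V_j(r)$ lies on $\gamma$ with probability at most $2^{-j}$. Hence we can fix $\gamma$ such that none of these chains is bad and
\begin{equation}\label{e:mass}
\|u\|_{\ell^2(\gamma\setminus\{y\})}^2\le2\sum_{j\ge0}2^{-j}\sum_{x\in V_j(l)\cup V_j(r)}|u(x)|^2.
\end{equation}
Then the off-diagonal part of $\hR$ on $\gamma\times\gamma$ has row and column sums at most $C\theta$. Moreover, for $w\in I$ and $w'\in I\setminus\{w\}$,
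\begin{equation}\label{e:small}
\sum_{x\in\gamma}\big(\hR(w,x)+\hR(x,w)\big)\le C\theta,\qquad|R(w,w')|\le\theta.
\end{equation}

\emph{Green's formula.} The path $\gamma$ leaves every compact set in both directions. By Jordan's curve theorem it separates the plane. Let $\Lambda$ be the open side containing $v$. For $x\in\gamma$, the edges at $x$ which enter $\Lambda$ define an arc $J(x)$, and $J(y)=I$. Either $x_0=y$, or the tree path from $y$ to $x_0$ runs in the other side. Thus $(H-t-i\eta)u=0$ on $\Lambda$. For $x'\in\gamma$ and $x\in V$ set
\[
\partial u(x')=\sum_{w\in J(x')}H(x',w)u(w),\qquad P(x,x')=\sum_{w\in J(x')}R(x,w)H(w,x').
\]
Applying $R$ to $(H-t-i\eta)(1_\Lambda u)$ gives
\begin{equation}\label{e:green}
1_\Lambda(x)u(x)=\sum_{x'\in\gamma}\big(R(x,x')\partial u(x')-P(x,x')u(x')\big).
\end{equation}
Here the terms from edges with both ends on $\gamma$ cancel in pairs. As $H$ is bounded, the sums converge absolutely and $\partial u\in\ell^2(\gamma)$.

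\emph{The estimate.} Let $\sigma=d^{-1/2}|u(y)|+\|u\|_{\ell^2(\gamma\setminus\{y\})}$. By Schur's test, the restriction of $R$ to $\ell^2(\gamma)$ has an inverse of norm at most $2T$. Likewise, $|P|\le\hR$ and (R1) bound the norm of $P$ on $\ell^2(\gamma)$ by $2d^{1/8}$. By \eqref{e:small}, the column $P(\cdot,y)$ has norm at most $CB\theta d^{-1/2}$ in $\ell^2(\gamma)$. For $x\in\gamma$ the left side of \eqref{e:green} vanishes, and so
\[
\|\partial u\|_{\ell^2(\gamma)}\le CTd^{1/8}\sigma.
\]
Now take $x=v$ in \eqref{e:green}. By \eqref{e:small},
\[
|u(v)+P(v,y)u(y)|\le CT\theta d^{1/8}\sigma,\qquad|P(v,y)-R(v,v)H(v,y)|\le2B\theta d^{-1/2}.
\]
Since $\theta d^{1/8}=d^{-1/8}$, the lemma follows from \eqref{e:mass}.
\end{proof}

\subsection{Growth of solutions}

\begin{lemma}\label{l:nosub}
Let $0<\delta\le1$ and $d\ge d_0(T,\delta)$. Suppose $\psi:V\to[0,1]$ is supported in $U'$ and $W\psi\ge(1+\delta)\psi+\delta$ on its support. Then $\psi=0$.
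\end{lemma}
\begin{proof}
Otherwise let $\mathcal C$ be a component of the support. Since $W\le T^2/d$, we are in the situation above with $c=\delta/T^2$. Put $p=\psi+\delta/2$ on $\mathcal C$ and $p=0$ elsewhere, so that $Wp\ge(1+\delta)p$ on $\mathcal C$.

At a vertex $y\in\mathcal C$, at most $Td/B$ gaps between consecutive tree neighbors are longer than $B$. Hence all but $7+d^{0.9}+2Td/B=o(d)$ of its neighbors in $\mathcal C$ are admissible children, and
\begin{equation}\label{e:super}
\sum_{v\text{ admissible child of }y}W(y,v)p(v)\ge(1+\delta/2)p(y).
\end{equation}
Let
\[
Z_k=\sum_{x\in V_k(x_0)}\frac{p(x)}{|R(x,x)|}|u(x)|^2,\qquad Z=\sup_kZ_k.
\]
The weights lie in $[\delta/(2T),2T]$. As $u\in\ell^2(V)$ and $u(x_0)\ne0$, we have $0<Z<\infty$.

Sum Lemma~\ref{l:prop} over the admissible $v$ in generation $k+1$. Each $y$ occurs at most $Td$ times, and each vertex occurs at most once as $l$ and once as $r$. So the weighted sum of the squared errors is at most $C_{T,\delta}d^{-1/4}Z$. By \eqref{e:super}, the main terms satisfy
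\[
\sum_v\frac{p(v)}{|R(v,v)|}|R(v,v)H(v,y)u(y)|^2\ge(1+\delta/2)Z_k.
\]
The triangle inequality gives
\[
\sqrt{Z_{k+1}}\ge\sqrt{(1+\delta/2)Z_k}-\sqrt{C_{T,\delta}d^{-1/4}Z}.
\]
Taking the supremum over $k$ yields a contradiction for large $d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:critical}]
Let $\delta\le1$. For invariant functions write $(\ph,\psi)=\E\ph(o)\psi(o)$. By mass transport, $W$ is symmetric for this pairing. Put
\[
Q(\psi)=(\psi,W\psi)-(1+\delta)(\psi,\psi)-2\delta(\psi,1).
\]
Define $\psi_0=f1_{U'}$ and $\psi_{n+1}=\min\{\psi_n,(W\psi_n-\delta)_+/(1+\delta)\}$. With $\ph=\psi_n-\psi_{n+1}\ge0$,
\[
Q(\psi_{n+1})-Q(\psi_n)=(\ph,W\ph)+\big(\ph,(1+\delta)(\psi_n+\psi_{n+1})-2(W\psi_n-\delta)\big)\ge0,
\]
because $(1+\delta)\psi_{n+1}\ge W\psi_n-\delta$ wherever $\ph>0$. The decreasing limit of $\psi_n$ satisfies the assumptions of Lemma~\ref{l:nosub}, so it vanishes. Therefore $Q(\psi_0)\le0$. This gives the required inequality with
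\[
\mathcal E(t)=3\delta\,\PP(o\in U)+\frac{2T^2}d\,\E\big[\deg(o)1\{o\in U\setminus U'\}\big].
\]
By \eqref{e:core}, \eqref{e:U} and Lemma~\ref{l:regular}, $\int\mathcal E\le CT\delta+CT^4d^{-0.04}$. It remains to decrease $\delta$.
\end{proof}

\section{The Dyson equation}\label{s:dyson}

We now consider a sequence of bounded stationary operators with $d\to\infty$, and suppress the index. After passing to a subsequence, $\deg(o)/d$ converges in law to a variable of mean at most one. If $b\to\infty$ slowly enough, the mean of $d^{-1}\deg(o)1\{\deg(o)\le bd\}$ converges to the mean of this limit. These variables are then uniformly integrable. Call $x$ a \emph{hub} if $\deg(x)>bd$. The probability that $o$ is a hub tends to zero.

Let $S(x,y)=|H(x,y)|^2$ if $x\sim y$ lie in $K$ and are not hubs, and $S(x,y)=0$ otherwise. Then $S1(o)$ is uniformly integrable and $\E S1(o)\le1$.

Fix $\tau>0$ and let $\eta\in[0,\tau]$ vary along the sequence. For $s\in\R$ put $z=s+i(\tau+\eta)$ and
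\[
m_x=R_z(x,x),\qquad\Sigma_x=\sum_yS(x,y)m_y,\qquad e_x=\frac1{m_x}-(q(x)-z-\Sigma_x).
\]
We have $|m_x|\le1/\tau$, $\int\im m_x\,ds=\pi$ and $\int|m_x|^2ds\le\pi/\tau$. The spectral measure of $\delta_x$ has mean $q(x)$ and variance at most $\deg(x)/d$. Hence
\begin{equation}\label{e:apriori}
\frac\tau{\deg(x)/d+|q(x)-z|^2}\le\im m_x\le|m_x|\le\frac{1+\tau^{-1}\sqrt{\deg(x)/d}}{|q(x)-z|}.
\end{equation}
A quantity tends to zero \emph{locally} if, for every $A>0$, it tends to zero in probability when $s-q(o)$ is uniform on $[-A,A]$ and independent of $(G,H,o)$. By \eqref{e:apriori}, $1/\im m_o$ is tight under each of these laws.

\begin{lemma}\label{l:dyson}
$e_o\to0$ locally.
\end{lemma}
\begin{proof}
Let $H'$ arise from $H$ by deleting the edges not contained in $K$, and define $m'$ accordingly. For invariant bounded operators put $\|X\|_2^2=\E\|X\delta_o\|^2$. Mass transport gives $\|X^*\|_2=\|X\|_2$, so this norm is unchanged under multiplication by invariant unitaries on either side. By Duhamel's formula and \eqref{e:core}, $\|e^{-irH}-e^{-irH'}\|_2\le r\sqrt{12/d}$ for $r\ge0$. Since $R_z=i\int_0^\infty e^{irz}e^{-irH}dr$, we get $\E\sup_s|m_o-m'_o|\to0$. By mass transport and uniform integrability, also
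\begin{equation}\label{e:replace}
\E\sum_yS(o,y)\sup_s|m_y-m'_y|=\E\big[S1(o)\sup_s|m_o-m_o'|\big]\to0.
\end{equation}

For $x\notin K$ we have $1/m'_x=q(x)-z$ and $\Sigma_x=0$. For $x\in K$, root a tree from Theorem~\ref{t:tree} at $x$. Deleting the other edges of its component changes $H'$ by at most $4d^{-1/2}$ in norm. Deleting one tree edge changes it by at most $d^{-1/2}$. The Schur complement formula on the tree thus gives
\begin{equation}\label{e:tree}
\frac1{m''_x}=q(x)-z-\sum_{y\text{ child of }x}|H(x,y)|^2\Gamma_y,\qquad|m''_x-m'_x|+|\Gamma_y-m'_y|\le\frac C{\tau^2\sqrt d}.
\end{equation}
Here $m''_x$ and $\Gamma_y$ are the Green functions at the roots of the tree and of the subtree at $y$. By \eqref{e:replace} and \eqref{e:tree} it remains to show that, locally,
\begin{equation}\label{e:hubs}
\sum_{x\sim o,\ x\text{ hub}}|H'(o,x)|^2|m'_x|\to0.
\end{equation}

Fix $\delta>0$. If $|m'_x|\ge\delta$ and $d$ is large, the imaginary part of \eqref{e:tree} shows
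\[
\sum_{y\sim x}|H'(x,y)|^21\{\im m'_y\ge\delta\}\le5\delta^{-2}.
\]
By mass transport and \eqref{e:weak},
\[
\E\int1\{\im m'_o\ge\delta\}\sum_{x\sim o,\ x\text{ hub}}|H'(o,x)|^21\{|m'_x|\ge\delta\}\,ds\le C\delta^{-3}\,\PP(o\text{ is a hub})\to0.
\]
The terms with $|m'_x|<\delta$ contribute at most $\delta\deg(o)/d$ to \eqref{e:hubs}. As $1/\im m'_o$ is locally tight and $\delta$ is arbitrary, \eqref{e:hubs} follows.
\end{proof}

Following \cite{AEK}, put
\[
F(x,y)=S(x,y)|m_xm_y|,\qquad f_x=\frac{\im m_x}{|m_x|},\qquad\alpha(x,y)=\arg m_x+\arg m_y.
\]
Let $\mathcal N=\{x:|e_x|\le\tau\}$. Take imaginary parts in the definition of $e_x$, before and after multiplying by $m_x$. For $x\in\mathcal N$ this gives
\begin{gather}
(Ff)_x=|m_x|\im\Sigma_x\le f_x\le(Ff)_x+3\tau|m_x|,\label{e:F}\\
|q(x)-s|\im m_x\le\sum_yF(x,y)|\sin\alpha(x,y)|+3\tau|m_x|.\label{e:sin}
\end{gather}
For an invariant $\chi(x,y)$, which may depend on $s$, write
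\[
\langle\chi\rangle=\E\int\sum_yF(o,y)\chi(o,y)\,ds.
\]
This is unchanged when $x$ and $y$ are exchanged. For $\chi:V\to[0,1]$, Cauchy--Schwarz and mass transport give
\[
\langle\chi(x)\rangle^2\le\frac\pi\tau\,\E\Big[S1(o)\int|m_o|^2\chi(o)\,ds\Big].
\]
In particular, $\langle1\rangle\le\pi/\tau$. If $\chi(o)\to0$ locally, the inner integral is bounded and, by \eqref{e:apriori}, tends to zero in probability. Therefore
\begin{equation}\label{e:negl}
\chi(o)\to0\text{ locally}\quad\Longrightarrow\quad\langle\chi(x)+\chi(y)\rangle\to0.
\end{equation}
By Lemma~\ref{l:dyson}, this applies to the indicator of $V\setminus\mathcal N$.

\section{Absolutely continuous spectrum}\label{s:ac}

\subsection{Passing to the real axis}

\begin{prop}\label{p:ui}
Fix $0<\eps<1<A$. Along any sequence of bounded stationary operators with $d\to\infty$, any $M\to\infty$ and any $\eta>0$,
\[
\E\int_{\eps<|t-q(o)|<A}\big(\im R_{t+i\eta}(o,o)-M\big)_+dt\to0.
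\]
\end{prop}
\begin{proof}
We may pass to subsequences, so we use the notation of Section~\ref{s:dyson}. The integrand vanishes unless $\eta<1/M$, so we may assume $\eta\to0$. Fix $\delta,\tau\in(0,\eps/2)$. Let $\omega(dt)=\pi^{-1}\tau((t-s)^2+\tau^2)^{-1}dt$ be the harmonic measure at $s+i\tau$. Put
\[
g_x(\zeta)=R_{\zeta+i\eta}(x,x),\qquad h=\frac{g_xg_y}{m_xm_y},\qquad\mathcal D(x,y)=\int\min\{1,\log^2|h|\}\,d\omega.
\]
We have $g_x(s+i\tau)=m_x$ and $0<\arg g_x<\pi$. Thus $\log|g_x/m_x|$ has mean zero and norm at most $\pi$ in $L^2(\omega)$, see the appendix.

\emph{Step 1: We show that}
\begin{equation}\label{e:rigid}
\langle f_xf_y\mathcal D\rangle\le C\tau+o(1).
\end{equation}
Let $T\to\infty$ so slowly that Proposition~\ref{p:critical} applies with $\int\mathcal E\to0$. Let $Y=\{x:|q(x)-s|\le T\}$, and let $\chi$ be the indicator of $x,y\in U\cap Y$. It depends on $s$ and $t$. Since $\deg(o)/d$ and $\log|m_o|$ are locally tight, $\omega\{t:o\notin U\cap Y\}\to0$ locally. By \eqref{e:negl}, $\langle\int(1-\chi)\,d\omega\rangle\to0$.

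Apply Proposition~\ref{p:critical} to $f1_Y$ and integrate against $\omega(dt)\,ds$. Since $W\ge F|h|\chi$, the upper bound on $f$ in \eqref{e:F} gives
\[
\Big\langle f_xf_y\int|h|\chi\,d\omega\Big\rangle\le\E\int f_o^21_Y(o)\,ds+o(1)\le\langle f_xf_y\rangle+3\pi\tau+o(1).
\]
Here we also take $T\to\infty$ so slowly that $\E\Leb\{s:o\in Y\setminus\mathcal N\}\to0$, which Lemma~\ref{l:dyson} permits. On the other hand, $\int\log|h|\,d\omega=0$ and Cauchy--Schwarz give
\[
\Big\langle f_xf_y\int(1+\log|h|)\chi\,d\omega\Big\rangle=\langle f_xf_y\rangle+o(1).
\]
Subtracting and using $r-1-\log r\ge\min\{1,\log^2r\}/C$, we obtain \eqref{e:rigid}.

\emph{Step 2: Reduction to edges.} Let
\[
X_x=\int(\im g_x-M)_+\,d\omega,\qquad\sigma_x=\frac{X_x}{\im m_x}\in[0,1],
\]
and let $\mathcal A=\{x:\eps/2\le|q(x)-s|\le A+1\}$. Half of the Poisson kernel lies within distance $\tau$ of its center. So the quantity in the proposition is at most $2\E\int X_o1_{\mathcal A}(o)\,ds$. By \eqref{e:sin} and $\int|m_o|^2ds\le\pi/\tau$,
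\begin{equation}\label{e:edges}
\frac\eps2\,\E\int X_o1_{\mathcal A}(o)\,ds\le\big\langle1_{\mathcal A}(x)\sigma_x|\sin\alpha|\big\rangle+C\sqrt{A\tau}+o(1).
\end{equation}

\emph{Step 3: Three kinds of edges.} By \eqref{e:negl}, we only need to consider $x,y\in\mathcal N$ in the bracket in \eqref{e:edges}.

First let $\min\{f_x,f_y\}<\delta$. Then
\[
|\sin\alpha|\le f_x+f_y\le2f_y1\{f_x<\delta\}+2f_x1\{f_y<\delta\}.
\]
By \eqref{e:F} and symmetry, these edges contribute at most
\[
4\,\E\int\min\{\delta,|m_o|\im\Sigma_o\}\,ds\le4\sqrt\delta\,\E\int\im\Sigma_o\,ds+4\delta\,\E\Leb\{s:|m_o|>\sqrt\delta\}\le C\sqrt\delta.
\]

Now let $f_x,f_y\ge\delta$, and let $c_*,M_*$ be the constants of Lemma~\ref{l:sector} for the parameter $\delta^3$. By \eqref{e:rigid}, the edges with $\mathcal D>c_*$ contribute at most $C\tau/(\delta^2c_*)+o(1)$.

On the remaining edges $\sigma_x|\sin\alpha|\le\delta^2$, once $M\ge M_*/\tau$. Indeed, if $|\sin\alpha|>\delta^2$, then Lemma~\ref{l:sector} gives $X_x\le\delta^3|m_x|\le\delta^2\im m_x$. Since $f_y\ge\delta$ and $Ff\le1$ on $\mathcal N$, these edges contribute at most $\delta\langle1_{\mathcal A\cap\mathcal N}(x)f_y\rangle\le CA\delta$.

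Altogether, the upper limit of the quantity in the proposition is at most
\[
\frac C\eps\Big(\sqrt\delta+A\delta+\frac\tau{\delta^2c_*}+\sqrt{A\tau}\Big).
\]
Let first $\tau\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Proofs of the main results}\label{s:proofs}
We keep the normalization, but $H$ need no longer be bounded. Its \emph{truncation} at level $n$ is obtained by giving weight zero to the edges at vertices of degree above $n$ and clipping $q$ to $[-n,n]$. Truncations are bounded and stationary. They eventually agree with $H$ on each finitely supported function. By essential self-adjointness they converge to $H$ in the strong resolvent sense.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\eps<1$ and $A^2=2/\eps$. By Chebyshev's inequality, $\E\mu_o\{|t-q(o)|\ge A\}\le\eps/2$. Put $O=\{t:\eps<|t-q(o)|<A\}$. By Proposition~\ref{p:ui} there are $d_0$ and $M$ such that
\[
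\E\int_O\big(\pi^{-1}\im R_{t+i\eta}(o,o)-M\big)_+dt\le\eps/2
\]
for all $d\ge d_0$, all $\eta>0$ and all bounded $H$. Truncation and Fatou's lemma extend this to all $H$. The measures $\pi^{-1}\im R_{t+i\eta}(o,o)\,dt$ converge weakly to $\mu_o$ as $\eta\to0$. Taking the supremum over continuous $0\le\ph\le1$ with compact support in $O$, we get
\begin{align*}
\mu_o^{\rm sing}(O)+\int_O(\rho_o-M)_+dt&=\sup_\ph\int\ph\,(d\mu_o-M\,dt)\\
&\le\liminf_{\eta\to0}\int_O\big(\pi^{-1}\im R_{t+i\eta}(o,o)-M\big)_+dt.
\end{align*}
Apply Fatou's lemma once more and undo the normalization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exist}]
We claim that $\E\mu_o\{|t-q(o)|>\eps\}\ge2\eps$ for some $\eps=\eps(L)>0$ and all large $d$. Theorem~\ref{t:main} then gives $\E\int\min\{\rho_o,M\}\,dt\ge\eps$, which implies both statements.

If the claim fails, there is a sequence with $d\to\infty$ and $\E\int\min\{1,|t-q(o)|\}\,d\mu_o\to0$. By truncation we may assume that the operators are bounded and satisfy \eqref{e:nondeg} with right side $d/(2L)$. Take $\tau=1$ and $\eta=0$ in Section~\ref{s:dyson}. Then $1/m_o-(q(o)-z)\to0$ locally, and Lemma~\ref{l:dyson} gives $\Sigma_o\to0$ locally.

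Let $\Xi$ be the sum of $S(o,y)$ over the neighbors counted in \eqref{e:nondeg}. By \eqref{e:apriori}, $\im\Sigma_o\ge c(L)\Xi$ for $|s-q(o)|\le1$. Hence $\Xi\to0$ in probability. But $\Xi\le L$ and, by \eqref{e:core}, $\E\Xi\ge1/(2L)-12/d$ for large $d$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:curv}]
By \eqref{e:curv}, $2k\le\deg\le d:=12Lk$. Up to unitary equivalence and an affine map, the normalized Laplacian has potential zero and weights $a(x,y)=2k/\sqrt{\deg(x)\deg(y)}\in[1/(6L),1]$. So both operators satisfy \eqref{e:nondeg} with a constant depending only on $L$. The absence of absolutely continuous spectrum is an event which does not depend on the root. If it had positive probability, conditioning on it would preserve stationarity and the hypotheses, in contradiction to Theorem~\ref{t:exist}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lap}]
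Here $q$ is the unscaled potential of the statement.

(a) The event $|\deg(o)-d|+|q(o)|>8L\sqrt d$ has probability at most $1/8$. Its contribution to $\E\deg(o)$ is at most $d/8+L\sqrt d\le d/4$. By mass transport, on average at least $d/2$ edges at $o$ have no endpoint of this kind. So \eqref{e:nondeg} holds with the constant $16L+2$.

(b) Consider a sequence with $L\to0$ and $d\to\infty$, and let $H=(\Delta+q-d)/\sqrt d$. Then $H(o,o)\to0$ in probability. By Theorem~\ref{t:main} it suffices to show that $\E\mu_o$ converges weakly to the semicircle law on $[-2,2]$, which has no atoms. For this we may truncate and pass to subsequences.

Take $\tau=2$, $\eta=0$ and $s$ uniform on $[-1,1]$. Let $m=-1/(z+m)$ be the Stieltjes transform of the semicircle law. By Lemma~\ref{l:dyson}, $m_o+1/(z+\Sigma_o)\to0$ in probability. Moreover, $S1(o)\to1$ in $L^1$. By mass transport,
\[
\E|m_o-m|\le\tfrac14\E|\Sigma_o-m|+o(1)\le\tfrac14\E|m_o-m|+o(1).
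\]
So the Stieltjes transform of $\E\mu_o$ converges to $m$ in the mean on a segment. By Montel's theorem it converges everywhere, which gives the weak convergence.
\end{proof}

\appendix
\section{A lemma on Herglotz functions}

Let $\omega$ be the harmonic measure of the upper half plane at $z_0$, and let $\|\cdot\|_p$ be the norm of $L^p(\omega)$. We recall from \cite[Chapter~III]{Ga} that a holomorphic function $\phi$ with bounded imaginary part lies in the Hardy spaces $H^p(\omega)$ for $1<p<\infty$. It satisfies $\int\phi\,d\omega=\phi(z_0)$ and $\|\phi-\re\phi(z_0)\|_p\le C_p\|\im\phi\|_p$. If $\phi(z_0)=0$, then $\|\re\phi\|_2=\|\im\phi\|_2$.

\begin{lemma}\label{l:sector}
For $\delta\in(0,1)$ there are $c_*,M_*>0$ with the following property. Let $g,\tilde g$ be bounded and holomorphic near the closed upper half plane, with positive imaginary parts. Put $h=g\tilde g/(g(z_0)\tilde g(z_0))$ and $\alpha=\arg g(z_0)+\arg\tilde g(z_0)$. If $|\sin\alpha|\ge\delta$ and $\int\min\{1,\log^2|h|\}\,d\omega\le c_*$, then
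\[
\int\big(\im g-M_*|g(z_0)|\big)_+d\omega\le\delta|g(z_0)|.
\]
\end{lemma}
\begin{proof}
Assume $|g(z_0)|=1$ and $c_*\le1$, and normalize $\log h(z_0)=0$. Since $|\im\log h|\le2\pi$, we have $\|\log|h|\|_4\le C$. Splitting at $|\log|h||=1$ gives
\[
\|\im\log h\|_2=\|\log|h|\|_2\le Cc_*^{1/4}.
\]
The interval $J=[0,\pi]\cap[\alpha-\pi,\alpha]$ has length $\pi-|\alpha-\pi|\le\pi-\delta$. As $\arg g=\alpha-\arg\tilde g+\im\log h$, the distance from $\arg g$ to $J$ is at most $|\im\log h|$.

Let $g_1=e^\phi$, where $\phi$ is holomorphic, $\re\phi(z_0)=0$, and $\im\phi$ is the Poisson integral of the point of $J$ nearest to $\arg g$. Then $\|\log g-\phi\|_2\le Cc_*^{1/4}$. Hence, as $c_*\to0$, we have $g(z_0)-g_1(z_0)\to0$ and $g-g_1\to0$ in $\omega$-measure, uniformly in the data.

Let $\vartheta$ be the midpoint of $J$ and $p=\pi/(\pi-\delta/2)>1$. Then $|g_1|^p\le C_\delta\re\big((e^{-i\vartheta}g_1)^p\big)$. Thus $g_1\in H^p(\omega)$, with norm bounded in terms of $\delta$. Choose $M_*$, depending only on $\delta$, such that $\int\min\{\im g_1,M_*\}\,d\omega\ge\im g_1(z_0)-\delta/2$. For small $c_*$ it follows that $\int\min\{\im g,M_*\}\,d\omega\ge\im g(z_0)-\delta$. Since $\int\im g\,d\omega=\im g(z_0)$, this is the claim.
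\end{proof}

\begin{thebibliography}{AHNR}
\bibitem[ASW]{ASW} M. Aizenman, R. Sims, S. Warzel, \emph{Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs}, Probab. Theory Related Fields 136 (2006).
\bibitem[AW]{AW} M. Aizenman, S. Warzel, \emph{Resonant delocalization for random Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. 15 (2013).
\bibitem[AEK]{AEK} O. Ajanki, L. Erd\H os, T. Kr\"uger, \emph{Quadratic vector equations on complex upper half-plane}, Mem. Amer. Math. Soc. 261 (2019).
\bibitem[AL]{AL} D. Aldous, R. Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. 12 (2007).
\bibitem[AHNR]{AHNR} O. Angel, T. Hutchcroft, A. Nachmias, G. Ray, \emph{Hyperbolic and parabolic unimodular random maps}, Geom. Funct. Anal. 28 (2018).
\bibitem[AB]{AB} A. Arras, C. Bordenave, \emph{Existence of absolutely continuous spectrum for Galton--Watson random trees}, Comm. Math. Phys. 403 (2023).
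\bibitem[BO]{BO} S. Becker, I. Oltman, \emph{Disorder on the hyperbolic square lattice I: Anderson delocalization and absolutely continuous spectrum}, arXiv:2609.20798.
\bibitem[BGK]{BGK} M. Bonnefont, S. Gol\'enia, M. Keller, \emph{Eigenvalue asymptotics and unique continuation of eigenfunctions on planar graphs}, Ann. Inst. Fourier 75 (2025), 1753--1795; arXiv:2104.03582.
\bibitem[B1]{B1} C. Bordenave, \emph{Sparse graphs and their Benjamini--Schramm limits: a spectral tour}, arXiv:2510.10299.
\bibitem[B2]{B2} C. Bordenave, \emph{Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.
\bibitem[BSV]{BSV} C. Bordenave, A. Sen, B. Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. 19 (2017).
\bibitem[BF]{BF} J. Breuer, R. Frank, \emph{Singular spectrum for radial trees}, Rev. Math. Phys. 21 (2009).
\bibitem[FHS]{FHS} R. Froese, D. Hasler, W. Spitzer, \emph{Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem}, Comm. Math. Phys. 269 (2007).
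\bibitem[Ga]{Ga} J. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.
\bibitem[He]{He} C. Herz, \emph{Sur le ph\'enom\`ene de Kunze--Stein}, C. R. Acad. Sci. Paris 271 (1970).
\bibitem[K]{K} M. Keller, \emph{Geometric and spectral consequences of curvature bounds on tessellations}, arXiv:1612.08676.
\bibitem[KLW]{KLW} M. Keller, D. Lenz, S. Warzel, \emph{Absolutely continuous spectrum for random operators on trees of finite cone type}, J. Anal. Math. 118 (2012).
\bibitem[KLPS]{KLPS} S. Klassert, D. Lenz, N. Peyerimhoff, P. Stollmann, \emph{Elliptic operators on planar graphs: unique continuation for eigenfunctions and nonpositive curvature}, Proc. Amer. Math. Soc. 134 (2006).
\bibitem[Kl]{Kl} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. 133 (1998).
\bibitem[Mi]{Mi} J. Miller, \emph{Two notes on subshifts}, Proc. Amer. Math. Soc. 140 (2012).
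\bibitem[N]{N} A. Nachmias, \emph{Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857.
\end{thebibliography}
\end{document}
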